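\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\be}{\bar\eta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sA}{\mathsf A}
\newcommand{\sL}{\mathsf L}
\newcommand{\E}{\mathbb E}
\newcommand{\defn}[1]{\medskip\noindent{\bf Definition.} [{\em #1}]\ }

\begin{document}

\title[Eyring--Kramers law for stirring with births and deaths]{An Eyring--Kramers law for the stirring process with births and deaths at the boundary}
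\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stirring process on $N$ sites with births and deaths in two boundary windows, at arbitrary local rates of order $jN$. When the limit equation has a metastable profile and $j$ is small but independent of $N$, we prove that the escape time is asymptotically exponential with mean $\mathsf C N^{\alpha}e^{N\mathcal V}$. The exponent $\alpha$ is produced by the correlations at the boundary. It is given by an explicit integral and in general it is not zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\eta\in\{0,1\}^{\{1,\dots,N\}}$ be a configuration and $M(\eta)$ its number of particles. The dynamics has generator
\begin{equation}\label{gen}
L=N^2L_0+jNL_b,\qquad L_0f=\sum_{z=1}^{N-1}\nabla_zf,\qquad L_bf(\eta)=\sum_{x\in I_0\cup I_1}c_x(\eta)[f(\eta^{(x)})-f(\eta)].
\end{equation}
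Here $\nabla_zf(\eta)=f(\eta^{(z,z+1)})-f(\eta)$ is the increment when the contents of $z$ and $z+1$ are exchanged, and $\eta^{(x)}$ is $\eta$ flipped at $x$. The windows $I_0$ and $I_1$ are the first and the last $K$ sites. For $x\in I_i$ the rate $c_x\ge0$ is any function of the configuration in $I_i$, the same for all $N$. With $E_u$ the expectation for the Bernoulli measure of density $u$, set
\[
B_i(u)=\sum_{x\in I_i}E_u[(1-\eta_x)c_x],\qquad D_i(u)=\sum_{x\in I_i}E_u[\eta_xc_x],\qquad i=0,1.
\]
The limit equation is the heat equation in $[0,1]$ with outer derivative $j(B_i-D_i)(\rho(i))$ at the endpoint $i$.

The current reservoirs of De Masi, Presutti, Tsagkarogiannis and Vares are, up to normalization, the case $B_1=1-u^K$, $D_0=1-(1-u)^K$, $B_0=D_1=0$. In \cite{DPTV} they bound the truncated correlations up to times of order $\log N$, with the aim of reaching the long time behavior and the stationary measure. Their limit equation has a single stationary profile, and that program was carried out in \cite{DPTV2,DPTV3,DPTV4}. Sharper correlation bounds and the density fluctuations were obtained in \cite{BGT1,BGT2}.

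For cooperative reservoirs there may be several stationary profiles. Landim, Mangi and Salvador \cite{LMS} pointed this out and proved the hydrodynamic limit and the dynamical large deviations for general rates. The limit equation then no longer describes the long time behavior, because the system eventually leaves a stable profile through a rare fluctuation. The questions are when this happens and which profile the stationary measure selects. For births and deaths in the bulk, metastability is posed as an open problem in \cite{FLT,Ts}, and \cite{Ts} proves an exponential lower bound on the mixing time.

Sharp asymptotics of such times are called Eyring--Kramers laws. The classical proofs use an explicit invariant measure, both in the reversible case \cite{BEGK} and without reversibility \cite{LMSeo}. For diffusions with unknown invariant measure a formula was derived heuristically by Bouchet and Reygner \cite{BR}. The process \eqref{gen} is not reversible, carries a current, and has an unknown invariant measure. Its optimal escape path is not constant in space and is not explicit.

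In this paper we prove an Eyring--Kramers law for \eqref{gen}, from any initial configuration in the well. We know of no earlier result of this precision for a boundary driven lattice gas. The prefactor contains a power $N^\alpha$ that is absent from the finite dimensional formula. It appears because the truncated pair correlation inside a window has order $N^{-1}\log N$ and is multiplied by rates of order $N$. A related logarithmic divergence is removed by renormalization in the work of Berglund, Di Ges\`u and Weber on the Allen--Cahn equation \cite{BDW}. Here there is no counterterm, and the divergence changes the lifetime. Our result requires $j$ small, and large $j$ remains open.

\section{Main result}

Let $B=B_0+B_1$, $D=D_0+D_1$ and $F=B-D$. We assume that $B,D>0$ in $(0,1)$ and that $F$ has simple zeros $0<a<b<1$, with $F>0$ in $[0,a)$ and $F<0$ in $(a,b)$. Fix $s_0\in(a,b)$ and $s_+\in(b,1)$ such that $F>0$ in $(b,s_+]$ and $\int_a^{s_+}\log(D/B)>0$. Any $s_+$ slightly larger than $b$ will do. The escape time is
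\[
\tau_N=\inf\{t\ge 0: M(\eta(t))\ge s_+N\}.
\]

Write $\chi(u)=u(1-u)$ and $h_i(u,H)=B_i(u)(e^H-1)+D_i(u)(e^{-H}-1)$. The Hamiltonian of macroscopic fluctuation theory \cite{MFT,LMS} is
\[
\cH(\rho,H)=\int_0^1\big(-\rho'H'+\chi(\rho)H'^2\big)dr+j\sum_{i=0,1}h_i(\rho(i),H(i)).
\]
Hamilton's equations $\dot\rho=\cH_H$, $\dot H=-\cH_\rho$ read
\begin{equation}\label{ham}
\begin{aligned}
&\dot\rho=\rho''-2(\chi(\rho)H')', &&\dot H=-H''-(1-2\rho)H'^2 &&\text{in }(0,1),\\
&\partial_{\rm out}\rho-2\chi(\rho)\partial_{\rm out}H=j\partial_Hh_i,\quad &&\partial_{\rm out}H=j\partial_uh_i &&\text{at }i=0,1.
\end{aligned}
\end{equation}
Fix a compact interval $\cJ\subset(0,1)$ that contains $[a,s_+]$ in its interior and no other zero of $F$.

\begin{prop}\label{inst}
For small $j$ there are functions $\rho_s(r)$, $\vp_s(r)$, $p(s)$, $\beta(s)$ of $s\in\cJ$, $r\in[0,1]$, with the following properties. The $C^6$ norms of $\rho_s-s$, $\vp_s-1$, $p-\log(D/B)$ and $\beta$ are at most $Cj$. Moreover $\beta\ge cj$, $\int\rho_s=s$ and $\int\vp_s\partial_s\rho_s=1$. With $H_s=p(s)\vp_s$ we have $\cH(\rho_s,H_s)=0$, and $(\rho_s,H_s)$ solves \eqref{ham} when $s$ evolves by $\dot s=p(s)\beta(s)$.
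\end{prop}

Thus $p$ has two simple zeros $a_j,b_j$, close to $a,b$, and $\rho_{a_j}$, $\rho_{b_j}$ are stationary profiles of the limit equation. The orbit that joins them is the \emph{instanton}. Define
\begin{gather}
V(s)=\int_{a_j}^sp,\qquad \mathcal V_j=V(b_j),\qquad
\Omega_i(u,H)=\partial_u\partial_Hh_i+\frac{B_ie^H}{1-u}+\frac{D_ie^{-H}}{u},\notag\\
\alpha_j=-\frac{j^2}{\pi}\sum_{i=0,1}\int_{-\infty}^{\infty}\chi\,\partial_u^2h_i\,\big(\chi\,\partial_u^2h_i+2\Omega_i\big)\,dt.\label{alpha}
\end{gather}
In \eqref{alpha} the integrand is evaluated at $(\rho(i),H(i))$ along the instanton. The integral converges because $\partial_u^2h_i$ is divisible by $p$ and $dt=ds/(p\beta)$.

\begin{thm}\label{main}
There are $j_0,c>0$ such that for every $j\in(0,j_0)$ there is $\mathsf C_j\in(0,\infty)$ with the following property. Let
\[
T_N=\mathsf C_j\,N^{\alpha_j}\,e^{N\mathcal V_j}.
\]
Then, uniformly over all initial configurations with $M(\eta)\le s_0N$, and for each $\vartheta>0$,
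\[
\E_\eta[\tau_N]=T_N\big(1+O(N^{-c})\big),\qquad
\E_\eta\big[e^{-\vartheta\tau_N/T_N}\big]=\frac1{1+\vartheta}+O(N^{-c}).
\]
\end{thm}

The constant $\mathsf C_j$ is given by the limit \eqref{const}.

As an example with $\alpha_j\neq0$, take a current reservoir in which particles leave only from the left and enter only from the right:
\[
c_1=\eta_1,\qquad c_N=(1-\eta_N)\big(\tfrac1{100}+8\eta_{N-1}\eta_{N-2}\big),
\]
all other rates being zero. The cubic $F$ has signs $+,-,+,-$ at $0,\frac1{20},\frac14,1$, so $b<\frac14$. The function $h_0$ is linear in $u$. Along the instanton $H>0$, hence $\partial_u^2h_1=(16-48u)(e^H-1)>0$ and $\Omega_1=16\chi(u)e^H>0$. Therefore $\alpha_j<0$.

Exchanging particles and holes, the theorem applies to the other well of a bistable system. This identifies the stationary measure.

\begin{cor}\label{cor}
Suppose that $F$ has exactly three zeros in $[0,1]$, all simple and interior, and that $j$ is small. Let $\rho^\pm$ be the two stable profiles and $T_N^\pm$ their lifetimes from Theorem \ref{main}. Under any stationary measure, the probability that the empirical density lies in a small weak neighborhood of $\rho^\pm$ is $T_N^\pm/(T_N^++T_N^-)+o(1)$.
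\end{cor}

When the two barriers are equal, large deviations cannot decide between the profiles. The corollary shows that the one with the larger $\alpha$ is selected, and that the constants $\mathsf C$ give the weights if the exponents are also equal.

\medskip
{\bf Scheme of proofs.} In Section \ref{s3} we construct the instanton and solve a Riccati equation along it. Section \ref{s4} contains estimates for product measures and for the stirring process. In Section \ref{s5} we show that the occupation measure, tilted along the instanton, has an $L^{1+\delta}$ density whose norm exceeds its mass by at most a small power of $N$. In Section \ref{s6} we correct $M/N$ into a reaction coordinate that evolves autonomously, up to errors that are polynomially small in a weak norm. These errors beat the loss of Section \ref{s5}, and Section \ref{s7} reduces the theorem to a one dimensional computation. The decomposition into flows in Lemma \ref{form} follows Jara and Menezes \cite{JM}. The chain rule argument in Lemma \ref{ent} goes back to Lu and Yau \cite{LY}.

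\medskip
Constants $C,c>0$ depend only on the rates and on $s_0,s_+$. We choose small parameters $\gamma$, $\delta$, $j_0$ in this order, with $j_0\le\delta^3$. Constants in $O(\cdot)$ may also depend on $j$, $\delta$ and the exponent of an $L^q$ norm. Throughout, $N$ is large and
\begin{equation}\label{eps}
N^{-2\gamma}\le\ve\le N^{-\gamma},\qquad n=\lceil\ve^{-2}\rceil.
\end{equation}
All estimates are uniform in $\ve$.

\section{The instanton}\label{s3}

Let $\Delta$ be the Neumann Laplacian in $[0,1]$, with eigenfunctions $e_0=1$, $e_k=\sqrt2\cos(\pi kr)$. Write $[u]_q=(e^{qu}-1)/q$, with $[u]_0=u$.

\medskip
{\bf Proof of Proposition \ref{inst}.} In terms of $\lambda=\log\frac{\rho}{1-\rho}-H$, the system \eqref{ham} becomes
\[
\dot\lambda=\Delta\lambda+(1-2\rho)\lambda'^2+j\sum_i\Big(\partial_uh_i+\frac{\partial_Hh_i}{\chi}\Big)\delta_i,\qquad
-\dot H=\Delta H+(1-2\rho)H'^2+j\sum_i\partial_uh_i\,\delta_i .
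\]
Put $\lambda=\bar\lambda+jU_1$ and $H=\bar H(1+jU_2)$, where $m=(\bar\lambda,\bar H)\in\mathbb R^2$ and $U=(U_1,U_2)$ has mean zero. Since $\partial_uh_i$ vanishes at $H=0$, the second equation can be divided by $\bar H$. We obtain
\[
\dot m=j\mathsf v(m,U),\qquad \dot U_1=\Delta U_1+\mathsf f_1(m,U),\qquad -\dot U_2=\Delta U_2+\mathsf f_2(m,U).
\]
These maps are smooth in $m$ and in $U\in H^1\times H^1$, and $\mathsf f_1,\mathsf f_2$ take values in the measures of total mass zero. On bounded sets they differ from functions of $m$ alone by terms of order $j$, with all their derivatives. Cut them off for $m$ outside a large disc.

Given a map $m\mapsto U(m)$ with $C^{20}$ norm at most $A$, let $m(t)$ be the flow of $j\mathsf v(m,U(m))$ and define
\[
\tilde U_1(m)=\int_0^\infty e^{t\Delta}\mathsf f_1\big(m(-t),U(m(-t))\big)dt,\qquad
\tilde U_2(m)=\int_0^\infty e^{t\Delta}\mathsf f_2\big(m(t),U(m(t))\big)dt .
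\]
The semigroup maps measures of total mass zero into $H^1$ with norm at most $Ct^{-3/4}e^{-2t}$. If $j$ is small in terms of $A$, the derivatives in $m$ of $\mathsf f_1,\mathsf f_2$ composed with the flow are at most $Ce^{t}$, with $C$ independent of $A$. So for $A$ large and $j$ small, $U\mapsto\tilde U$ preserves the ball of radius $A$ and is a contraction in the sup norm. Its fixed point is $C^{19}$ and its graph is invariant; this is the Lyapunov--Perron construction. The equations express $U''$ through $U'$ and derivatives in $m$. Iterating this gives joint $C^8$ bounds in $(m,r)$.

Use $s=\int\rho$ and $\bar H$ as coordinates on the graph. Since $\cH=-\int\chi\lambda'H'+j\sum_i h_i$, the function $\cH/(j\bar H)$ is within $Cj$ in $C^8$ of $B(s)[1]_{\bar H}+D(s)[-1]_{\bar H}$. The latter has positive derivative in $\bar H$ and vanishes at $\bar H=\log(D/B)$. So the zero set of $\cH/(j\bar H)$ is a curve $s\mapsto(\rho_s,H_s)$. As $\cH$ is conserved, the flow is tangent to this curve where $\bar H\ne0$, and by continuity everywhere. Let $\vp_s$ be the multiple of $1+jU_2$ with $\int\vp_s\partial_s\rho_s=1$, and define $p$ by $H_s=p\vp_s$.

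Finally set
\[
\cK(\varrho,P,q)=\frac{\cH(\varrho,qP)}q=\int\big(-\varrho'P'+q\chi(\varrho)P'^2\big)+j\sum_i\big(B_i(\varrho(i))[P(i)]_q+D_i(\varrho(i))[-P(i)]_q\big).
\]
Let $\beta=\cK_q$, evaluated at $(\rho_s,\vp_s,p(s))$. It lies between $cj$ and $Cj$, and $\dot s=\int\vp\,\cH_H=\partial_q(q\cK)=p\beta$. \qed

\medskip
From now on $\dot s$ denotes the function $p\beta$. Hamilton's equations, divided by $p$ where needed, give at $(\rho_s,\vp_s,p)$
\begin{equation}\label{first}
\cK=0,\qquad \cK_P=\dot s\,\partial_s\rho,\qquad \cK_\varrho+\dot s\,\partial_s\vp+\beta p'\vp=0 .
\end{equation}

We also need the next order. Let $g=(g_{kl}(s))_{1\le k,l\le n}$ be symmetric. We identify it with the kernel $\sum g_{kl}e_k(r)e_l(r')$ and with the corresponding operator, and set $\|g\|=\max(k^2+l^2)|g_{kl}|$. For $y$ in the span of $e_0,\dots,e_n$ let $y_\ve=e^{\ve\Delta}y$ and
\begin{gather}
P_1=\int y\,\partial_s\vp+gy-\int\partial_s\rho\;gy,\qquad p_1=p'\int\vp y,\label{P1}\\
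2\cR_g(y)=\dot s\int y\,(\partial_sg)y+\beta p'\int y\,gy+\beta p''\Big(\int\vp y\Big)^2+\cK''[y,P_1,p_1].\notag
\end{gather}
Here $\cK''$ is the second differential of $\cK$ at $(\rho_s,\vp_s,p)$, with one modification. Its term $2\mathsf m_iy(i)^2$, where $\mathsf m_i=j\partial_u^2h_i/(2p)$, is replaced by $2\mathsf m_iy_\ve(i)^2$.

\begin{lemma}\label{ric}
After shrinking $\cJ$ slightly, there is $g$ with $\|g\|+\|\partial_sg\|+\|\partial_s^2g\|\le Cj$ such that $\cR_g(y)=0$ whenever $\int y=0$. The coefficients of $\cR_g$ in the basis $(e_k)$ are bounded by $C$.
\end{lemma}

{\em Proof.} We have $\|ge_l\|_{H^1}\le C\|g\|\,l^{-1/2}$. The only term of $2\cR_g$ that differentiates $y$ is $-2\int y'(gy)'$. The only other one whose coefficient is not of order $j$ is $2p\int\chi\,((gy)')^2$. So the equation for $k,l\ge1$ is
\[
\dot s\,\partial_sg_{kl}=\pi^2(k^2+l^2)g_{kl}-\mathcal F_{kl}(s,g),\qquad |\mathcal F_{kl}|\le C(j+j\|g\|+\|g\|^2).
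\]
The function $\mathcal F$ is quadratic in $g$, and its first two derivatives in $s$ satisfy the same bound. Cut off $\dot s$ near the ends of $\cJ$ and let $s(t)$ be its flow. The map
\[
g\mapsto\int_0^\infty e^{-\pi^2(k^2+l^2)t}\,\mathcal F_{kl}\big(s(t),g(s(t))\big)\,dt
\]
is a contraction of a ball of radius $Cj$ in $C^2(\cJ,\|\cdot\|)$, and its fixed point is the solution. The coefficients with $k=0$ or $l=0$ are bounded in the same way as $\mathcal F_{kl}$. \qed

\section{Estimates for product measures and for the stirring process}\label{s4}

Let $r_x=(x-\frac12)/N$ and $\sigma_x=1-2\eta_x$. For $s\in\cJ$ let $\nu=\nu_s$ be the product measure with means $\rho_s(r_x)$. We write $\|\cdot\|_q$ for its $L^q$ norms, and
\[
\be_x=\eta_x-\rho_s(r_x),\quad \be_A=\prod_{x\in A}\be_x,\quad \langle\psi,\be\rangle=\sum_x\psi(r_x)\be_x,\quad
\Gamma(f,f')=\frac{N^2}2\sum_z\nabla_zf\,\nabla_zf'.
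\]
Also $\Gamma(f)=\Gamma(f,f)$ and $\cE(f)=\nu(\Gamma(f))$. The \emph{slice} $s$ is the set $\{M=Ns\}$. On it $|\sum_x\be_x|\le C/N$. The change of variables $\eta\to\eta^{(z,z+1)}$ gives, for every $f$,
\begin{equation}\label{ibp}
\nu\big(f(\be_z-\be_{z+1})\big)=-\tfrac12\nu\big((\eta_z-\eta_{z+1})\nabla_zf\big)+\tfrac jN\,\nu(f\zeta_z),
\end{equation}
where $\zeta_z$ is a function of $(\eta_z,\eta_{z+1})$ with $|\zeta_z|\le C$. Taking $f=1$ shows that $\zeta_z$ is centered.

In the next two lemmas $u\ge0$ is supported on the slice $s$ and $\nu(u^2)=1$.

\begin{lemma}\label{ent}
${\rm Ent}:=\nu(u^2\log u^2)\le C(\cE(u)+\log N)$.
\end{lemma}

{\em Proof.} Let $\mu=u^2\nu$ and $|\theta_z|\le1$. The sum $\sum\theta_z\zeta_z$ is subgaussian under $\nu$, so the entropy inequality gives $\mu((\sum\theta_z\zeta_z)^2)\le CN({\rm Ent}+1)$. Denoting the exchange by a superscript $z$, we have $\nabla_z(u^2G)=(uG+u^zG^z)\nabla_zu+uu^z\nabla_zG$. Hence \eqref{ibp} gives, for any $G$,
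\begin{equation}\label{unc}
\Big|\mu\Big(G\sum_z\theta_z(\be_z-\be_{z+1})\Big)\Big|\le C\sqrt{\kappa\,\mu(G^2)}+C\sum_z|\theta_z|\,\|\nabla_zG\|_\infty,\qquad \kappa=\frac{\cE(u)+j^2({\rm Ent}+1)}N.
\end{equation}
Let $X_k=k^{-1}\sum_{x\le k}\be_x$. Then $X_k-X_N$ is a sum of the form in \eqref{unc}, and $|X_N|\le CN^{-2}$. The choice $G=X_k$ gives $\mu(X_k^2)\le C(1/k+\kappa)$. The difference $X_k-\be_k$ is also such a sum, over the bonds $z<k$ only. The choice $G=G_k:=\mu(\be_k\,|\,\eta_{k+1},\dots,\eta_N)$ then gives $\mu(G_k^2)\le C(1/k+\kappa)$. By the chain rule for the entropy,
\[
{\rm Ent}\le C\sum_k\mu(G_k^2)\le C\log N+C\cE(u)+Cj^2({\rm Ent}+1),
\]
and the last term is absorbed for small $j$. \qed

\begin{lemma}\label{form}
Let $A\subset I_i$ be nonempty and $|\psi|\le1$. Then $|\nu(u^2E)|\le C(\cE(u)+\log N)$ for each of the functions
\[
N(\be_z-\be_{z+1}),\qquad \frac{\langle\psi,\be\rangle^2}N,\qquad N\be_A\ \ (|A|\ge2),\qquad \be_A\langle\psi,\be\rangle,\qquad \sum_z\psi(r_z)\be_z\be_{z+1}.
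\]
\end{lemma}

{\em Proof.} The first case follows from \eqref{ibp}, the second from the entropy inequality and Lemma \ref{ent}. For the others take $i=0$. We claim that
\begin{equation}\label{flow}
E=\xi\Big\{N\sum_z(\be_z-\be_{z+1})(\theta\be)_z+\sum_z\be_z(\theta'\be)_z\Big\}+E^0,\qquad |E^0|\le C\log N.
\end{equation}
Here $\xi$ is $1$ or a monomial in sites to the left of all bonds used. The matrices $\theta,\theta'$ have entries bounded by $C/(z+y)$ and vanish for $y\in\{z,z+1\}$.

For $N\be_A$ let $x<y$ be the two largest sites of $A$. Join $(x,y)$ to a uniform point of $[\frac N8,\frac N4]\times[\frac{3N}8,\frac N2]$ by a monotone lattice path that runs just above the straight segment. The path avoids the diagonal, and it uses a given edge at $(x',y')$ with probability at most $C/(x'+y')$. Telescoping $\be_{x'}\be_{y'}$ along the path and averaging gives \eqref{flow}. For $\be_A\be_y$ with $y>K+1$, move $x=\max A$ in the same way to a uniform site of $[x,y-1]$. For $\be_z\be_{z+1}$, move $z$ to a uniform site of $[1,z]$. In these two cases the total flow through any edge is at most $1$. The nearest neighbor terms of the second sum in \eqref{flow} are put into $E^0$.

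By Hilbert's inequality $\theta$ has operator norm at most $C$, and its squared Hilbert--Schmidt norm is at most $C\log N$. Let $\xi_z$ be bounded centered functions of $(\eta_z,\eta_{z+1})$. Then
\[
\log\nu\big(e^{c|\theta\be|^2}\big)\le C\log N,\qquad \log\nu\big(e^{c|\sum_z\xi_z(\theta\be)_z|}\big)\le C\log N .
\]
These follow as in the proof of the Hanson--Wright inequality \cite{RV}. The first is obtained by linearizing the square with a Gaussian vector. For the second, choose a random set $S$ and keep the terms with $z,z+1\in S$, $y\notin S$. By Jensen's inequality this costs a factor $8$ in the exponent, and integrating over $\eta|_S$ reduces the bound to the first.

By the entropy inequality and Lemma \ref{ent}, both $|\theta\be|^2$ and $|\sum\xi_z(\theta\be)_z|$ have mean at most $C(\cE(u)+\log N)$ under $u^2\nu$. The same holds for $\theta'$. Apply \eqref{ibp} and the Cauchy--Schwarz inequality to the first sum in \eqref{flow} to conclude. \qed

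\defn{Polynomials}
A polynomial is a function $E=\sum_AE(A)\be_A$ whose degree is bounded by a constant. Then $\|E\|_2^2\asymp\sum E(A)^2$, and $\|E\|_q\le C_q\|E\|_2$ by hypercontractivity \cite[Ch.~10]{OD}. We write $\partial_x$ for the derivative in $\be_x$. For a bond $z$ we write
\[
E=E_\emptyset+\be_zE_z+\be_{z+1}E_{z+1}+\be_z\be_{z+1}E_{z,z+1},
\]
with coefficients that do not depend on $\eta_z,\eta_{z+1}$. Set
\[
\sL E=N^2\sum_z(\be_z-\be_{z+1})(E_{z+1}-E_z),\qquad \cP_t=e^{t\sL},\qquad \|E\|_{-1}^2=\sum_AE(A)\,[(1-\sL)^{-1}E](A).
\]

On the coefficients, $\sL$ acts as the stirring process of finite sets. As in \cite{DPTV} we use Liggett's inequality \cite[Prop.~VIII.1.7]{Li}:
\begin{equation}\label{lig}
\sum_{A'\supset A''}\cP_t(A,A')\le\prod_{x\in A''}\sum_{y\in A}\cP_t(y,x)\le C\mathsf p_t^{|A''|},\qquad \mathsf p_t=\frac1{1+N\sqrt t}+\frac1N .
\end{equation}
In particular the set contains two neighboring sites at time $t$ with probability at most $C\mathsf p_t$. Finally let $Y_k=N^{-1/2}\langle e_k,\be\rangle$ for $0\le k<N$, and $y=\sum_{k\le n}Y_ke_k$.

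\begin{lemma}\label{poly}
{\rm(a)} Let $F_z$ be polynomials not depending on $\eta_z,\eta_{z+1}$, and let $\xi_z$ be bounded centered functions of these two variables. Then
\[
\Big\|\sum_z\xi_zF_z\Big\|_2^2+N^2\Big\|\sum_z(\be_z-\be_{z+1})F_z\Big\|_{-1}^2\le C\sum_z\|F_z\|_2^2 .
\]
{\rm(b)} $\|E\|_{-1}^2\le C\kappa\|E\|_2^2$ holds with $\kappa=|Z|/N$ if every monomial of $E$ meets a set $Z$. It holds with $\kappa=1/N$ if every monomial contains two neighboring sites, and with $\kappa=N^{-2}\log N$ if every monomial contains two sites of $I_i$.

\noindent{\rm(c)} Let $\xi$ be a bounded centered function of $\eta|_{I_i}$, and let $E'$ be the average of $\xi E$ over $\eta|_{I_i}$. Then $\|\xi E-E'\|_{-1}\le CN^{-1/2}\|E\|_2$ and $\|E'\|_2\le C\max_{x\in I_i}\|\partial_xE\|_2$.

\noindent{\rm(d)} If $E=N^{-1}\sum_{x,x'}\mathsf k(x,x')\be_x\be_{x'}=\sum_{k,l}\hat{\mathsf k}_{kl}Y_kY_l$ with $\mathsf k$ symmetric, then
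\[
\|E-\nu(E)\|_{-1}^2\le C\sum_{k,l}\frac{\hat{\mathsf k}_{kl}^2}{1+k^2+l^2}+\frac CN\Big(\frac1N\sum_x|\mathsf k(x,x)|\Big)^2 .
\]
\end{lemma}

{\em Proof.} In the first sum of (a) each monomial occurs for a bounded number of $z$. The second bound follows by duality with the Dirichlet form of $\sL$. If the monomials of $E$ belong to a family $\mathcal S$, the Schur test gives $\kappa=\sup_A\int e^{-t}\cP_t(A,\mathcal S)\,dt$. Thus (b) follows from \eqref{lig}, and (c) follows from (b).

For (d), take a quadratic test polynomial and fill the diagonal of its kernel with the value at a neighboring point. The Dirichlet form on the square of the filled kernel is at most $C$ times its stirring Dirichlet form. The $e_k\otimes e_l$ diagonalize the former, with eigenvalues comparable to $k^2+l^2$. Duality gives the bound when $\mathsf k$ vanishes on the diagonal. The diagonal terms give a constant and a linear polynomial, to which (b) applies site by site. Removing them changes each $\hat{\mathsf k}_{kl}$ by at most $2N^{-2}\sum|\mathsf k(x,x)|$. \qed

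\medskip
We write $O^*(N^{-\kappa})$ for a quantity whose $L^q$ norms are all $O(n^CN^{-\kappa})$. We fix $\gamma$ so that $n^C\le N^{1/10}$ for the finitely many exponents $C$ that occur.

\begin{lemma}\label{llt}
If $A\subset I_i$ and $|A|=2$, then
\[
\big\|N\cP_\ve\be_A-y_\ve(i)^2+\nu(y_\ve(i)^2)\big\|_2=O(\ve).
\]
For the stirring process of rate one on the half line and fixed two point sets $A,A'$, the transition probability satisfies $\cP^+_t(A,A')=\frac2{\pi t}(1+O(t^{-c}))$ as $t\to\infty$.
\end{lemma}

{\em Proof.} The kernel of $N\cP_\ve\be_A$ is $\mathsf k(x,x')=\frac{N^2}2\cP_\ve(A,\{x,x'\})\le C/\ve$. On $e_k\otimes e_l$ with $k,l\le n$, the generators of two stirring and of two independent particles differ only when the particles are neighbors, and then by $O(n^2)$. Duhamel's formula and \eqref{lig} give
\[
\hat{\mathsf k}_{kl}=e^{-\pi^2(k^2+l^2)\ve}e_k(i)e_l(i)+O^*(1/N).
\]
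By \eqref{lig} and the spectral theorem, the Dirichlet form of $N\cP_\ve\be_A$ is $O(\ve^{-2})$. Filling the diagonal as above, we find that the modes with $\max(k,l)>n$ have norm $O(\ve^{-1}n^{-1})+O^*(N^{-1/2})$. This proves the first claim. By Parseval's identity it also gives
\[
N^2\cP_{2\ve}(A,A')=2\Big(\sum_{k\in\mathbb Z}e^{-2\pi^2k^2\ve}\Big)^2+O(\ve^{1/2})=\frac{1+O(\ve)}{\pi\ve}.
\]
By this time the particles reach the other endpoint with probability smaller than any power of $1/N$. Every large $t$ equals $2N^2\ve$ for some $N,\ve$ as in \eqref{eps}, so the second claim follows. \qed

\medskip
We end with the expansion that connects $L$ with $\cK$. Let $x_0=1$ and $x_1=N$. For a smooth $P$ and a real $q$ write
\[
j\sum_{x\in I_i}c_x(\eta)[\sigma_xP(i)]_q=\sum_{A\subset I_i}\hat w(A)\prod_{x\in A}(\eta_x-\rho_s(i)),\qquad
w_i=\sum_{A\ne\emptyset}\hat w(A)\be_A-\be_{x_i}\sum_x\hat w(\{x\}).
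\]
The linear coefficients of $w_i$ add up to zero. At $(P,q)=(\vp,p)$ its quadratic coefficients add up to $\mathsf m_i$. Substitute $\eta=\rho_s+\be$, sum by parts and use Taylor's formula. The result is
\begin{multline}\label{exp}
N^2\sum_z\big[(\eta_z-\eta_{z+1})(P(r_{z+1})-P(r_z))\big]_q+jN\sum_xc_x[\sigma_xP(r_x)]_q\\
=N\cK+\langle\cK_\varrho,\be\rangle-q\sum_zP'(r_z)^2\be_z\be_{z+1}+N(w_0+w_1)+\mathsf h+\frac1N\sum_z\xi_z+O\Big(\frac1N\Big).
\end{multline}
Here $\cK$ is evaluated at $(\rho_s,P,q)$, and an atom of $\cK_\varrho$ at $i$ is paired with $N\be_{x_i}$. The term $\mathsf h$ is a bounded function of the two windows that does not depend on $N$; it includes the end corrections of the Riemann sums. The $\xi_z$ are bounded centered functions of $(\eta_z,\eta_{z+1})$. All terms are smooth in $(P,q)$, and for bounded $P$ they grow at most polynomially in $\|P\|_{C^4}$.

\section{Bounds on the occupation measure}\label{s5}

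Fix $s_-<s_1<a$ in the interior of $\cJ$, with $\int_a^{s_1}\log(D/B)<\int_a^b\log(D/B)$. For small $j$ we then have $V(s_-)\ge V(s_1)+c$ and $\max(V(s_1),V(s_0))\le\mathcal V_j-c$. We shrink $\cJ$ if necessary so that $V(s)\ge c(s-a_j)^2$ in $\cJ$. Levels such as $s_1N$ are rounded to integers.

\begin{lemma}\label{ret}
From any configuration with $M<s_1N$, the mean hitting time of $\{M=s_1N\}$ is $O(1)$.
\end{lemma}

{\em Proof.} Let $\tau'$ be this time. Let $f_t$ be the density of the process killed at $\tau'$ with respect to the uniform measure $\nu^0$, and $\mathcal D_t=\sum_z\nu^0((\nabla_z\sqrt{f_t})^2)$. The initial entropy is at most $CN$, and the flips produce entropy at rate at most $CjN$. Therefore $N\int_0^T\mathcal D_t\,dt\le C(1+jT)$.

Let $\mathsf G=\sum_x\sigma_xc_x$, so that $LM=jN\mathsf G$. The conditional mean of $\mathsf G$ given $M$ is $F(M/N)+O(1/N)$. It is obtained by exchanging the sites of the windows with random sites, and each such exchange is a product of at most $2N$ nearest neighbor ones. Hence
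\[
\big|\nu^0\big(f_t[\mathsf G-F(M/N)]\big)\big|\le C\sqrt{N\mathcal D_t}+C/N.
\]
Since $F\ge c$ in $[0,s_1]$, we get $1\ge j\big(cT\,\mathbb P(\tau'>T)-C\sqrt{T(1+jT)}\big)-o(1)$. For $T=4/(cj)$ and small $j$ this gives $\mathbb P(\tau'>T)\le\frac12$, uniformly in the initial configuration. \qed

\defn{The occupation measure}
An \emph{inner phase} starts at time $0$ if $M\ge s_1N$, and otherwise when $M$ reaches $s_1N$. It ends when $M$ reaches $s_-N$ or $s_+N$. In the first case a new inner phase starts when $M$ returns to $s_1N$. For $\omega>0$ let $\mu(\eta)$ be the mean time spent at $\eta$ during the inner phases before $\tau_N$, discounted by $e^{-\omega t}$. Let $\cT$ be the total mass of $\mu$.

\medskip
Dynkin's formula gives
\begin{equation}\label{dyn}
\mu(Lf)=\omega\mu(f)+{\rm out}(f)-{\rm in}(f),
\end{equation}
where ``in'' and ``out'' are the discounted entrance and exit measures. The exit measure has mass $\mathsf P=\E[e^{-\omega\tau_N}]$ on the slice $s_+$, and some mass $n_-$ on the slice $s_-$. The entrance measure has mass at most $1$ on slices between $s_1$ and $s_0$, plus mass at most $n_-$ on the slice $s_1$.

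From now on $s=M(\eta)/N$, and $\be$ is centered with $\rho_s$. Define
\begin{gather*}
S=NV(s)+\langle H_s,\be\rangle,\qquad \hat\nu(\eta)=\frac{\nu_s(\eta)}N,\qquad v=\frac{e^S\mu}{\hat\nu},\qquad u=v^{(1+\delta)/2},\\
\cZ=e^{N(\max(V(s_0),V(s_1))+C\delta)}+n_-e^{N(V(s_1)+C\delta)},\qquad \cN=\|v\|_{L^{1+\delta}(\hat\nu)}+\cZ .
\end{gather*}
Since $\hat\nu(\eta)\ge e^{-CN}$ and $|S-NV(s)|\le CjN$, the function $e^S{\rm in}/\hat\nu$ has norm at most $\cZ$ in $L^{1+\delta}(\hat\nu)$. This is why no assumption on the initial configuration is needed. Note also that an $L^q(\hat\nu)$ norm is at most the largest of the $L^q(\nu_s)$ norms on the slices.

\begin{prop}\label{apr}
$\hat\nu(\Gamma(u))\le C\log N\;\cN^{1+\delta}$ and $\cN\le N^{C\delta}(\hat\nu(v)+\cZ)$.
\end{prop}

{\em Proof.} For $\eta\neq\eta'$ let $\mathsf q(\eta,\eta')=\hat\nu(\eta)L(\eta,\eta')e^{S(\eta')-S(\eta)}$. At every inner $\eta$, \eqref{dyn} reads
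\[
v(\eta)\hat\nu(\eta)\big(\omega-L(\eta,\eta)\big)=\sum_{\eta'}v(\eta')\mathsf q(\eta',\eta)+e^{S(\eta)}{\rm in}(\eta),
\]
and $v=0$ elsewhere. Multiply by $v(\eta)^\delta$ and sum. We use the refined Young inequality \cite{KM}
\[
(1+\delta)\,v'v^\delta\le v'^{1+\delta}+\delta v^{1+\delta}-\delta\big(v'^{(1+\delta)/2}-v^{(1+\delta)/2}\big)^2,
\]
and keep the last term only for the exchanges. This gives
\begin{equation}\label{en}
c\delta\,\hat\nu(\Gamma(u))\le\hat\nu\big(u^2(W+\delta W^*)\big)+2\cZ\|v\|_{L^{1+\delta}(\hat\nu)}^{\delta}.
\end{equation}
Here $W=e^{-S}Le^S$ and $W^*=e^{-S^*}L^\dagger e^{S^*}$, where $e^{S^*}=\hat\nu e^{-S}$ and $L^\dagger$ is the transposed matrix.

Since $V'=\int H\partial_s\rho$, a flip at $x$ changes $S$ by $\sigma_x\big(H(r_x)+N^{-1}\langle\partial_sH,\be\rangle\big)+O(1/N)$. Apply \eqref{exp} with $P=H$, $q=1$, and expand in $N^{-1}\langle\partial_sH,\be\rangle$. The term of order $N$ is $N\cH=0$. The linear term is $\langle\cH_\rho+\dot s\,\partial_sH,\be\rangle=0$. What remains is a bounded function plus finitely many terms from Lemma \ref{form}, each with coefficient at most $Cj$. The Taylor remainder is dominated by one of these terms.

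The same holds for $W^*$. Indeed a flip changes $S^*$ by the same expression with $\lambda=\log\frac\rho{1-\rho}-H$ in place of $H$. The corresponding Hamiltonian $\cH^*$ is obtained from $\cH$ by replacing $h_i$ with
\[
\frac\rho{1-\rho}B_ie^{-\lambda}+\frac{1-\rho}\rho D_ie^\lambda-B_i-D_i .
\]
It satisfies $\cH^*(\rho,\log\frac\rho{1-\rho}-H)=\cH(\rho,H)$ identically. So on our curve $\cH^*=0$, $\cH^*_\lambda=-\dot\rho$ and $\cH^*_\rho=\dot\lambda$, and again the first two orders cancel.

Lemma \ref{form}, applied slice by slice, bounds the first term on the right of \eqref{en} by $Cj\hat\nu(\Gamma(u))+(Cj\log N+C)\hat\nu(u^2)$. Since $j\le\delta^3$, the first claim follows.

For the second claim we may assume $\cZ\le\|v\|_{L^{1+\delta}(\hat\nu)}$. By the first claim and Lemma \ref{ent}, the probability measure proportional to $u^2\hat\nu$ has entropy at most $C\log N$ relative to $\hat\nu$. Jensen's inequality for $v^{-\delta}$ under this measure gives $\hat\nu(v)\ge N^{-C\delta}\|v\|_{L^{1+\delta}(\hat\nu)}$. \qed

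\section{The reaction coordinate}\label{s6}

\defn{Negligible functions}
A function is negligible if on each slice it is the sum of a polynomial with $\|\cdot\|_{-1}=O(N^{-c})$ and a function whose $L^q(\nu_s)$ norms are all $O(N^{-c})$. The exponent $c$ does not depend on $\delta$ or $j$. We write $E\simeq E'$ if $E-E'$ is negligible. A \emph{macroscopic scalar} is a function $\theta(s,\ve)$ that does not depend on $N$ and satisfies $|\theta|\le Cj^2\log n+O(1)$, $\partial_s\theta=O(n^C)$.

\defn{The coordinate $\ell$}
Take $w_i$ at $(P,q)=(\vp_s,p(s))$, and split $w=w_0+w_1$ into its linear part $w^1$ and the rest $w^{\ge2}$. The coefficients of $w^1$ add up to zero in each window. So $-\sL R^1=Nw^1$ has a linear solution supported in the windows, with coefficients $O(1/N)$. With $g$ from Lemma \ref{ric}, set
\[
R=R^1+N\int_0^\ve\cP_tw^{\ge2}\,dt,\qquad Q=\frac12\sum_{k,l}g_{kl}Y_kY_l,\qquad
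N\ell=M+\langle\vp_s,\be\rangle+Q+\bar R,
\]
where $\bar R$ is $R$ truncated to $[-1,1]$.

\medskip
Thus $\sL R=-Nw+N\cP_\ve w^{\ge2}$. Let $Z$ be the set of sites within distance $N\ve^{1/3}$ of an endpoint. The coefficients of $R$ on monomials not contained in $Z$ are smaller than any power of $1/N$, and we ignore them. For a family $\mathcal S$ of sets and $|A|\ge2$, \eqref{lig} gives $\sum_{A'\in\mathcal S}\cP_t(A,A')^2\le C\mathsf p_t^2\,\cP_t(A,\mathcal S)$. Integrating in time we obtain, for $x\ne x'$,
\begin{equation}\label{Rb}
\begin{gathered}
\|R\|_2\le C\ve^{1/2},\qquad \|\partial_xR\|_2+\Big(\sum_z\|R_{z,z+1}\|_2^2\Big)^{1/2}\le \frac{C\ve^{1/4}}{\sqrt N},\\
\|\partial_x\partial_{x'}R\|_2\le \frac{C\log N}N,\qquad \cE(R)\le C\log N.
\end{gathered}
\end{equation}
The last bound comes from $\sum_A R(A)(-\sL R)(A)\le C+CN^2\int_0^{2\ve}\mathsf p_t^2\,dt$ and the identity
\begin{equation}\label{Gz}
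\nabla_zR=(\eta_z-\eta_{z+1})G_z,\qquad G_z=R_{z+1}-R_z+d_zR_{z,z+1},\qquad d_z=\rho_s(r_{z+1})-\rho_s(r_z).
\end{equation}
The same bounds hold when the coefficients of $R$ are differentiated in $s$.

The bound $\|g\|\le Cj$ gives $\cE(Q)\le C\log n$ and $\sup|g(r,r')|\le Cj\log n$. It also gives $|Q|\le CjN$ and $|\partial_xQ|\le C$ pointwise. Hence $|\ell-s|\le Cj$, and the jumps $\mathsf u=N[\ell(\eta')-\ell(\eta)]$ are bounded. Set
\[
\Xi=\sum_{\eta'\neq\eta}L(\eta,\eta')\,[\mathsf u]_{q}\qquad\text{at }q=p(\ell(\eta)).
\]

\begin{prop}\label{coord}
There is a macroscopic scalar $\Theta_2$ such that
\[
\Xi\simeq\Theta(s):=\Theta_1(s)\log(N^2\ve)+\Theta_2(s,\ve),\qquad
\Theta_1=\frac{j^2}{2\pi p}\sum_i\chi\,\partial_u^2h_i\big(\chi\,\partial_u^2h_i+2\Omega_i\big),
\]
where the summand is evaluated at $(\rho_s(i),H_s(i))$.
\end{prop}

{\em Proof.} By \eqref{Rb} and hypercontractivity, the event that $\bar R\ne R$ at $\eta$ or at a neighboring configuration has probability smaller than any power of $1/N$. Since $\Xi$ is polynomially bounded, we may ignore the truncation.

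\medskip
{\bf Step 1. The terms without $R$.} Define $\ell^0$, $\mathsf u^0$, $\Xi^0$ by omitting $R$. Let $P_1,p_1$ be as in \eqref{P1}, with $\int\psi y$ replaced by $N^{-1/2}\langle\psi,\be\rangle$ for $\psi=\vp,\partial_s\vp$. Put
\[
P=\vp+N^{-1/2}P_1+\frac1{2N}\sum_{k,l}\partial_sg_{kl}Y_kY_l .
\]
For an exchange at $z$ and for a flip at $x$ we have respectively
\begin{align*}
\mathsf u^0&=(\eta_z-\eta_{z+1})(P(r_{z+1})-P(r_z))+\tfrac12N^{-3}(\eta_z-\eta_{z+1})^2\partial_1\partial_2g(r_z,r_z)+O^*(N^{-4}),\\
\mathsf u^0&=\sigma_xP(r_x)+N^{-1}\mathsf b_x+O^*(N^{-3/2}).
\end{align*}
Here $\mathsf b_x$ is deterministic, does not depend on $N$, and satisfies $|\mathsf b_x|\le C(1+\sup|g|)$. In the second line we used $\int\vp\,\partial_s\rho=1$. Moreover
\[
p(\ell^0)=p+N^{-1/2}p_1+N^{-1}\Big(p'Q+\frac{p''}{2N}\langle\vp,\be\rangle^2\Big)+O^*(N^{-3/2}).
\]
Insert these in \eqref{exp} and expand around $(\vp,p)$ to second order. The remainder is $O^*(N^{-1/2})$. The terms of order $N$ and $\sqrt N$ vanish by \eqref{first}; note that $\cK_P$ annihilates $gy-\int\partial_s\rho\,gy$. The following terms are negligible.
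\begin{itemize}
\item Centered functions of a window of size $O^*(1)$, possibly multiplied by a quadratic expression in the fields. Here Lemma \ref{poly}(c) applies.
\item Terms $N^{-1/2}Y\sum_z\psi(r_z)\be_z\be_{z+1}$, with $Y$ a normalized linear field. Here Lemma \ref{poly}(b) applies, except to the products of two factors at the same site, which are $O^*(N^{-1/2})$.
\item Terms $\sqrt N\,\xi Y$, where $\xi$ is a derivative of $w_i$ in $(P,q)$. The part of $Y$ outside the window is covered by Lemma \ref{poly}(a),(b). The part inside gives a function of the window of size $O^*(1)$ and mean $O^*(1/N)$.
\end{itemize}
Therefore
\begin{equation}\label{X0}
\Xi^0\simeq Nw+\mathcal Q+\int\chi\,\partial_1\partial_2g(r,r)\,dr+\theta,
\end{equation}
where the macroscopic scalar $\theta$ is the limit of the means of $\mathsf h$ and of the terms with $\mathsf b_x$. The quadratic form $\mathcal Q$ is $\cR_g$ without the terms $\mathsf m_iy_\ve(i)^2$, evaluated on the full field. This means that $\int\psi y$ becomes $N^{-1/2}\langle\psi,\be\rangle$, $y(i)$ becomes $\sqrt N\be_{x_i}$, $-\int y'(gy)'$ becomes $N^{-1/2}\langle(gy)'',\be\rangle$, and $\int\vp'^2y^2$ becomes $\sum\vp'(r_z)^2\be_z\be_{z+1}$.

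For $k,l\le n$ the coefficients $\hat{\mathsf k}_{kl}$ of $\mathcal Q$ agree with those of this part of $\cR_g$ up to $O^*(1/N)$. For $k>n$ we have $\sum_{l\le k}\hat{\mathsf k}_{kl}^2\le C\log N$. For the nearest neighbor sum this is Bessel's inequality. The term with $(gy)''$ has no such modes. Every other term contains a factor $P_1$ or $p_1$, whose coefficient in the mode $l$ has $H^1$ norm at most $C(1+l)^{-1/2}$.

By Lemma \ref{poly}(d), the centered part of the modes above $n$ has squared $\|\cdot\|_{-1}$ norm $O(n^{-1}\log N)+O^*(1/N)$. The terms of degree at least $3$ in $N\cP_\ve w^{\ge2}$ are $O^*(N^{-1/2})$ by \eqref{lig}. With Lemma \ref{llt} we get
\[
\mathcal Q+N\cP_\ve w^{\ge2}\simeq\nu(\mathcal Q)+\cR_g(y)-\nu(\cR_g(y)).
\]
By Lemma \ref{ric} every term of $\cR_g(y)$ contains $Y_0$, which is $O(N^{-3/2})$ on the slice. So $\cR_g(y)\simeq0$. Also $|\nu(\cR_g(y))|\le C$, because $|\int\chi(\rho_s)e_l|\le C(1+l)^{-2}$.

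Up to $O^*(1/N)$, the means $\nu(\mathcal Q)$ and $\nu(\cR_g(y))$ are integrals that do not depend on $N$. The term of $\nu(\mathcal Q)$ with two derivatives combines with the integral in \eqref{X0}:
\[
\int\chi\,(\partial_1^2g+\partial_1\partial_2g)(r,r)\,dr=-\frac12\int\chi(\rho_s)'\,\frac d{dr}g(r,r)\,dr .
\]
This integral and the others linear in $g$ have coefficients of order $j$. After an integration by parts they are bounded by $Cj\sup|g|+O(1)$. The terms quadratic in $g$ are bounded by $C\sum k^2g_{kl}^2\le Cj^2\log n$. We conclude that
\begin{equation}\label{step1}
\Xi^0\simeq Nw-N\cP_\ve w^{\ge2}+\text{macroscopic scalar}.
\end{equation}

\medskip
{\bf Step 2. The terms with $R$.} Replacing $p(\ell)$ by $p(\ell^0)$ in the terms of $\Xi^0$ costs $O(\|R\|_2)$. For the rest we use $[\mathsf u^0+\mathsf r]_q=[\mathsf u^0]_q+e^{q\mathsf u^0}[\mathsf r]_q$, where $\mathsf r$ is the jump of $R$. In every $L^q$ norm,
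\[
p(\ell)-p(s)=O(N^{-1/2}),\qquad \mathsf u^0=O(1/N)\ \text{ for exchanges},\qquad \mathsf u^0-\sigma_x\vp(i)=O(N^{-1/2})\ \text{ for flips}.
\]
Let $\mathsf DR=\sum_x\partial_s\rho(r_x)\partial_xR$. By \eqref{Rb}, $\|\mathsf DR\|_2\le C\sqrt{N\ve}$ and $\|\partial_x\mathsf DR\|_2\le C\ve^{1/4}$. A flip at $x$ has $\mathsf r=\sigma_x(\partial_xR-\mathsf DR/N)+O(\ve^{1/4}/N)$. Taylor's formula and \eqref{Rb} then give
\begin{multline}\label{step2}
\Xi-\Xi^0\simeq N^2\sum_z\Big\{\eta_z-\eta_{z+1}+(\eta_z-\eta_{z+1})^2\big(H(r_{z+1})-H(r_z)\big)\Big\}G_z\\
+j\sum_x\mathsf a_x(N\partial_xR-\mathsf DR)+p\,\Gamma(R)+2p\,\Gamma(Q,R),
\end{multline}
where $\mathsf a_x=\sigma_xc_xe^{\sigma_xH(i)}$ for $x\in I_i$. In freezing $p(\ell)$ in the first sum we used $N\sum_{z\in Z}\|G_z\|_2\le C(|Z|\log N)^{1/2}$.

We shall use repeatedly a consequence of Lemma \ref{poly}(b).

\smallskip
$(*)$ {\em If all nonconstant monomials of a polynomial $E$ meet $Z$ and $\|E\|_2\le C\log N$, then $E\simeq\nu(E)$.}
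\smallskip

Let $\mathsf J=-\rho'+2\chi(\rho)H'$ be the current along the instanton. The curly bracket in \eqref{step2} equals $\be_z-\be_{z+1}+N^{-1}(\mathsf J(z/N)+\xi_z)+O(N^{-2})$, with $\xi_z$ bounded and centered. We treat these pieces in turn.

The piece $\be_z-\be_{z+1}$ gives $\sL R$, plus a term with $d_zR_{z,z+1}$ that is negligible by Lemma \ref{poly}(a). The piece $\xi_z$ gives a centered polynomial, negligible by Lemma \ref{poly}(a) and $(*)$. The piece $O(N^{-2})$ is bounded by $\sum_z\|G_z\|_2\le C(N^{-1}\log N)^{1/2}$. In the piece with $\mathsf J$ write
\begin{equation}\label{Gz2}
G_z=\partial_{z+1}R-\partial_zR+(\be_{z+1}-\be_z+d_z)R_{z,z+1}.
\end{equation}
The terms with $R_{z,z+1}$ are negligible by Lemma \ref{poly}(a) and \eqref{Rb}. By \eqref{ham}, $-\mathsf J'=\dot s\,\partial_s\rho$, $\mathsf J(0)=j\partial_Hh_0$ and $\mathsf J(1)=-j\partial_Hh_1$. A summation by parts therefore turns the remaining term into
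\[
\dot s\,\mathsf DR-jN\sum_i\partial_Hh_i\,\partial_{x_i}R
\]
up to a negligible error.

Now $\sum_{x\in I_i}\nu(\mathsf a_x)=\partial_Hh_i+O(1/N)$ and $j\sum_i\partial_Hh_i=\dot s$. So $\dot s\,\mathsf DR$ cancels against the mean of the coefficient of $\mathsf DR$ in \eqref{step2}. The centered part of that coefficient gives a negligible term by Lemma \ref{poly}(c). What is left of the boundary terms is
\[
jN\sum_i\sum_{x\in I_i}\Big\{(\mathsf a_x-\nu(\mathsf a_x))\,\partial_xR+\nu(\mathsf a_x)(\partial_xR-\partial_{x_i}R)\Big\}.
\]
The first term is equivalent to its mean by Lemma \ref{poly}(c), \eqref{Rb} and $(*)$. The same holds for the second by \eqref{Gz2}, \eqref{Rb} and $(*)$. Up to $O(N^{-c})$ the total mean is $N\sum_i\nu(w_i^\sharp R)$, where
\[
w_i^\sharp=\frac j{\chi}\Big(\sum_{x\in I_i}\be_x\,\mathsf a_x^{\rm av}-\partial_Hh_i\,\be_{x_i}\Big).
\]
Here $\mathsf a_x^{\rm av}$ is the average of $\mathsf a_x$ over $\eta_x$, and the coefficients are frozen at the density $\rho_s(i)$. The quadratic coefficients of $w_i^\sharp$ add up to
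\[
\frac j\chi\sum_{x\ne x'}E_{\rho_s(i)}[\partial_{x'}\mathsf a_x]=\frac{j\,\Omega_i}\chi .
\]

Next, $\Gamma(R)\simeq\cE(R)$ by $(*)$. The polynomial $\Gamma(Q,R)$ also has norm at most $C\log N$. Its nonconstant monomials that miss $Z$ form a linear polynomial. This is a sum over $z$ of $N^2\nu(G_z)$ times linear fields of size $O^*(N^{-3/2})$. Since $\sum_z|\nu(G_z)|\le C/N$ by \eqref{Gz} and \eqref{lig}, it is negligible. So $(*)$ applies to $\Gamma(Q,R)$ as well.

The term $\sL R$ cancels the first two terms in \eqref{step1}, and we have shown that
\begin{equation}\label{step3}
\Xi\simeq N\sum_i\nu(w_i^\sharp R)+p\,\cE(R)+2p\,\nu(\Gamma(Q,R))+\text{macroscopic scalar}.
\end{equation}

\medskip
{\bf Step 3. The means.} The means in \eqref{step3} only involve sites in $Z$. So we may replace $\chi(\rho_s(r_x))$ by $\chi=\chi(\rho_s(i))$ near $i$, and drop $d_z$ in \eqref{Gz}, at a cost $O(N^{-c})$. Then the mean of $\Gamma(E,R)$ becomes that of $-E\,\sL R$. For $E=Q$, Duhamel's formula as in Lemma \ref{llt} gives
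\[
\sum_i\chi^2\,\mathsf m_i\,\big[g-e^{\ve\Delta}g\,e^{\ve\Delta}\big](i,i),
\]
which is a macroscopic scalar.

Let $t^*=N^2\ve$, and let $(\cdot,\cdot)$ be the scalar product for the Bernoulli measure of density $\rho_s(i)$ on the half line. The contribution of the endpoint $i$ to the first two terms in \eqref{step3} is a constant, coming from $R^1$, plus
\[
\int_0^{t^*}\big(w_i^\sharp+pw_i,\cP_t^+w_i^{\ge2}\big)\,dt-p\int_{t^*}^{2t^*}\big(w_i,\cP_t^+w_i^{\ge2}\big)\,dt .
\]
The terms of degree at least $3$ in the integrands are $O(t^{-3/2})$ by \eqref{lig}. Those of degree $2$ are given by Lemma \ref{llt}. Up to $O(N^{-c})$, the result is a smooth function of $s$ plus
\[
\frac2\pi\,\chi^2\,\mathsf m_i\Big(\frac{j\Omega_i}\chi+p\,\mathsf m_i\Big)\log t^*.
\]
The sum over $i$ of these coefficients is $\Theta_1$. \qed

\section{Proof of Theorem \ref{main}}\label{s7}

We first check that negligible functions have small integrals. Taylor's formula gives, on each slice,
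\[
|NV(\ell)-S|\le C\big(N^{-1}\langle\vp-1,\be\rangle^2+|Q|+1\big).
\]
We have $|\vp-1|\le Cj$ and $\sum_k(\sum_lg_{kl}^2)^{1/2}\le Cj$, and linear fields are subgaussian. Therefore
\begin{equation}\label{mom}
\hat\nu\big(e^{q|NV(\ell)-S|}\big)=O(1)\qquad\text{for }q\le c/j .
\end{equation}
Split $\hat\nu(v)$ according to whether $S-NV(\ell)\le\delta\log N$, and use H\"older's inequality and \eqref{mom} on the complement. With Proposition \ref{apr} we get
\begin{equation}\label{low}
\cN\le N^{C\delta}\big(\mu(e^{NV(\ell)})+\cZ\big).
\end{equation}

\begin{lemma}\label{pair}
Let $|\Psi|\le1$ and $|\Psi'|\le\sqrt N$. Suppose that on each slice $E$ is a polynomial with $\|E\|_{-1}\le\kappa$, or a function whose $L^q$ norms are all $O(\kappa)$. Then
\[
\big|\mu\big(e^{NV(\ell)}\Psi(\ell)E\big)\big|\le N^{C\delta}\kappa\,\cN.
\]
\end{lemma}

{\em Proof.} The integral is $\hat\nu(vGE)$, with $G=\Psi(\ell)e^{NV(\ell)-S}$. Let $\bar G=|G|+\Gamma(G)^{1/2}$. The increment of $NV(\ell)-S$ under an exchange is bounded by
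\[
C\big(|\ell-s|/N+|\nabla_zQ|+|\nabla_zR|+\mathsf u^2/N\big),
\]
and $\Gamma(N\ell)=O(N)$ in every $L^q$. By \eqref{mom}, $\bar G$ therefore has norm at most $N^{\delta}$ in $L^{4/\delta}(\hat\nu)$. The second case of the lemma is then H\"older's inequality.

In the first case write $E=E'-\sL E'=E'+\sum_z(\be_z-\be_{z+1})F_z$, with $E'=(1-\sL)^{-1}E$. The functions $E'$, $N^{-1}\sum\zeta_zF_z$ and $\mathsf F=N^{-1}(\sum F_z^2)^{1/2}$ have all their $L^q$ norms $O(\kappa)$. Apply \eqref{ibp} and use $|\nabla_zv|\le C|\nabla_zu|\,(v+v^z)^{(1-\delta)/2}$. Besides terms covered by the second case, we obtain the bound
\[
C\,\hat\nu(\Gamma(u))^{1/2}\,\hat\nu\big(v^{1-\delta}\bar G^2\mathsf F^2\big)^{1/2}+C\,\hat\nu(v\bar G\mathsf F).
\]
H\"older's inequality and Proposition \ref{apr} conclude the proof. \qed

\medskip
Since $V\ge0$, the lemma has the following consequence. If all $L^q$ norms of $E$ are $O(N^{-c})$, then splitting at $|E|=N^{-c/2}$ gives
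\begin{equation}\label{tail}
\mu(|E|)\le N^{-c/2}\cT+N^{-1}\cN .
\end{equation}
Also $\mu(|\ell-a_j|>N^{-1/3})$ is at most $e^{-cN^{1/3}}\cN$.

Let $\beta_3=\frac12\cK_{qq}(\rho_s,\vp_s,p)$ and define
\[
\sA(l)=\exp\Big\{-\int_{a_j}^l\frac{\Theta+p'\beta_3}\beta\Big\},\qquad
\phi_0(l)=\sqrt N\int_{\min\cJ}^l\frac{e^{-NV}}{\sA\beta},\qquad
f_\phi(l)=\int_{a_j}^l\phi\,\sA\,e^{NV}.
\]
Since $|\Theta|\le Cj^2\log N+O(1)$ and $\beta\ge cj$, the function $\sA$ lies between $N^{-\delta}$ and $N^{\delta}$.

\begin{lemma}\label{one}
If $\phi$ is $1$, $l$ or $\phi_0$, then
\[
N\mu\big(Lf_\phi(\ell)\big)=\mu\big((e^{NV}\sA\beta\phi')(\ell)\big)+O\big(N^{-c}(\cN+\sqrt N\,\cT)\big).
\]
\end{lemma}

{\em Proof.} Let $\Phi=\phi\sA$. With the sums taken over all jumps and $q=p(\ell)$, set
\[
\Xi_2=\frac1N\sum L(\eta,\eta')\,\partial_q[\mathsf u]_q,\qquad \Xi_3=\frac1{2N}\sum L(\eta,\eta')\,\partial_q^2[\mathsf u]_q .
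\]
Taylor's formula gives
\begin{equation}\label{tay}
Ne^{-NV(\ell)}Lf_\phi(\ell)=\Phi\,\Xi+\Phi'\,\Xi_2+\Phi p'\,\Xi_3+O\Big(\frac{\Xi_2}N\sup(|\Phi|+|\Phi'|+|\Phi''|)\Big).
\end{equation}
The supremum is over the points within $C/N$ of $\ell$. Each of $\Xi_2-\beta(s)$ and $\Xi_3-\beta_3(s)$ is a sum of centered functions of the windows, plus a term whose $L^q$ norms are $O(N^{-c})$. In particular both are negligible.

Write $\Phi'=\phi\sA'+\phi'\sA$. By Proposition \ref{coord} and the definition of $\sA$, the quantity $\Xi+p'(\ell)\Xi_3+(\sA'/\sA)(\ell)\Xi_2$ is a sum of negligible functions multiplied by weights of size $O(\log N)$. Here we also replace $s$ by $\ell$ in the scalars, at a cost $O^*(N^{-1/2})$. By Lemma \ref{pair} its contribution is $O(N^{-c}\cN)$. For $\phi=1$ and $\phi=l$ the same lemma handles $\phi'\sA(\Xi_2-\beta(\ell))$ and the remainder.

For $\phi=\phi_0$ the term $\phi'\sA\,\Xi_2$ contributes $\sqrt N\mu(\Xi_2/\beta(\ell))$, and we must compare it with $\sqrt N\,\cT$. Split the centered window function $\xi$ in $\Xi_2$ as $(\xi-\cP_{1/N}\xi)+\cP_{1/N}\xi$. By \eqref{lig},
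\[
\|\xi-\cP_{1/N}\xi\|_{-1}\le CN^{-3/4},\qquad \|\cP_{1/N}\xi\|_2\le CN^{-1/4}.
\]
Apply Lemma \ref{pair}, with $\Psi$ a constant multiple of $e^{-NV}/\beta$, to the first part. Apply \eqref{tail} to the second part and to the other small terms. Finally, the part of the remainder in \eqref{tay} that contains $\phi_0'$ or $\phi_0''$ contributes at most $N^{1/2+C\delta}\mu\big((|p(\ell)|+N^{-1/2})\,\Xi_2\big)$. This is within the stated error by \eqref{tail} and the sentence following it. \qed

\medskip
{\bf Bound on $\cN$.} Take $\phi=(l-a_j)-k(\phi_0-\phi_0(a_j))$. With $k=N^{C\delta}$ we have $k|\phi_0(l)-\phi_0(a_j)|\ge2|l-a_j|$. Then $f_\phi\le0$ everywhere, and $f_\phi(\ell)\le-e^{N(V(s_-)-C\delta)}$ on the slice $s_-$. Also $|{\rm in}(f_\phi)|\le\cZ$, if the constant in the definition of $\cZ$ is large enough. Lemma \ref{one} and \eqref{dyn} give
\[
\mu\big((e^{NV}\sA\beta)(\ell)\big)+Nn_-e^{N(V(s_-)-C\delta)}\le N^{1/2+C\delta}\cT+N\cZ+N^{-c}\cN .
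\]
By \eqref{low} the last term is absorbed for small $\delta$. As $V(s_-)\ge V(s_1)+c$, the part of $\cZ$ containing $n_-$ is absorbed too. Using $\max(V(s_0),V(s_1))\le\mathcal V_j-c$, we obtain
\begin{equation}\label{fin}
n_-\le\cZ\le e^{-cN}\big(\cT+e^{N\mathcal V_j}\big),\qquad \cN\le N^{1/2+C\delta}\,\cT+e^{N(\mathcal V_j-c)} .
\end{equation}

\medskip
{\bf The escape time.} Take $f=\sqrt Nf_{\phi_0}$. Lemma \ref{one} and \eqref{fin} give
\[
\mu(Lf)=\cT\big(1+O(N^{-c})\big)+O\big(e^{N(\mathcal V_j-c)}\big).
\]
On the slice $s_+$ we have $\ell\ge b_j+c$. There Laplace's method gives $f(\ell)=T_N(\ve)(1+O(N^{-c}))$, with
\[
T_N(\ve)=\frac{2\pi\,\sA(b_j)\,e^{N\mathcal V_j}}{\beta(a_j)\sqrt{p'(a_j)|p'(b_j)|}} .
\]
For $l\le a_j$ we have $|f(l)|\le N^C$, since $V$ decreases there. By \eqref{fin}, the exit through $s_-$ and the entrance term in \eqref{dyn} are then $O(e^{-cN}(\cT+T_N(\ve)))$.

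Suppose $\omega=O(1/T_N(\ve))$. Then $\omega\mu(|f|)$ satisfies the same bound. Indeed, in a small fixed neighborhood of $a_j$ we have $|f|\le e^{-cN}T_N(\ve)$. Outside it $|f|\le2T_N(\ve)$, while the mass of $\mu$ there is at most $e^{-cN}\cN$. Thus \eqref{dyn} becomes
\[
\cT=\big(\mathsf P+O(N^{-c})\big)T_N(\ve).
\]
By Lemma \ref{ret}, the discounted time spent outside the inner phases is $O(1+n_-)$. Hence
\begin{equation}\label{lap}
\E\int_0^{\tau_N}e^{-\omega t}dt=\frac{1-\mathsf P}\omega=\big(\mathsf P+O(N^{-c})\big)T_N(\ve),
\end{equation}
uniformly as $\omega\downarrow0$. In that limit \eqref{lap} shows first that $\tau_N$ has finite mean, and then that $\E[\tau_N]=T_N(\ve)(1+O(N^{-c}))$. For $\omega=\vartheta/T_N(\ve)$ it gives $\mathsf P=(1+\vartheta)^{-1}+O(N^{-c})$.

\medskip
{\bf The prefactor.} Since $dt=ds/(p\beta)$, definition \eqref{alpha} reads $\alpha_j=-2\int_{a_j}^{b_j}\Theta_1/\beta$. Therefore
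\[
\log\sA(b_j)=\alpha_j\log N+\Upsilon(\ve),\qquad
\Upsilon(\ve)=\frac{\alpha_j}2\log\ve-\int_{a_j}^{b_j}\frac{\Theta_2(s,\ve)+p'\beta_3}\beta\,ds,
\]
and $\Upsilon$ does not depend on $N$. On the other hand, $\E[\tau_N]$ does not depend on $\ve$. So $\Upsilon$ varies by $O(N^{-c})$ on the interval \eqref{eps}, for every large $N$. Chaining these intervals shows that $\Upsilon(\ve)$ has a finite limit as $\ve\to0$, and that it converges at a polynomial rate. The theorem follows with
\begin{equation}\label{const}
\mathsf C_j=\frac{2\pi}{\beta(a_j)\sqrt{p'(a_j)|p'(b_j)|}}\;\exp\Big\{\lim_{\ve\to0}\Upsilon(\ve)\Big\}.
\end{equation}
\qed

\medskip
{\bf Proof of Corollary \ref{cor}.} Choose $s_0<b<s_+$ close to $b$. Cut the trajectory at the successive passages from $\{M\le s_0N\}$ to $\{M\ge s_+N\}$ and back. Given the past, an upward passage has mean duration $T_N^-(1+o(1))$.

Fix a weak neighborhood of $\rho^-=\rho_{a_j}$. By \eqref{tail}, the sentence following it, \eqref{fin} and Lemma \ref{ret}, the mean time spent outside this neighborhood during an upward passage is $o(T_N^-)$. The symmetric statements hold for the downward passages. For fixed $N$ the durations have uniformly bounded second moments. The martingale law of large numbers then gives the long run fractions of time, from any initial configuration. Averaging over a stationary initial law proves the claim. \qed

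\end{document}
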